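# Efficient Cluster-Robust Inference for Quadratic Forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the efficiency bound, with its exact constant, for quadratic forms of regression coefficients when the number of covariates is proportional to the sample size and the cluster covariance matrices are unknown. The bound adds two explicit terms to the Cramér–Rao variance. With Gaussian errors it holds at almost every fixed coefficient vector, for clusters of any size, and for every valid confidence interval, however constructed. A local version holds for non-Gaussian errors. We construct a data-driven interval that attains the bound and has exact asymptotic coverage without normality. The standard leave-out estimator can be arbitrarily inefficient. With independent homoskedastic errors and moderate signal, however, its standard error exceeds the bound by at most 6.1%.

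**Keywords:** Efficiency bound, many covariates, clustered data, leave-out estimation, variance components

**JEL codes:** C12, C13, C55

## 1 Introduction

Consider the regression
$$Y_g=W_g\gamma+U_g,\qquad \mathbb E U_g=0,\qquad g=1,\dots,G,\tag{1.1}$$
with fixed regressors, independent clusters, and unknown covariance matrices $\Sigma_g=\mathbb EU_gU_g'$. The target is
$$\theta=\gamma'A_0\gamma\tag{1.2}$$
for a known symmetric matrix $A_0\ne0$. The dimension $d$ of $\gamma$ may be proportional to the sample size $n$. Variance components in the wage model of Abowd, Kramarz and Margolis (1999) take this form. After stacking two regressions, so does the moment condition that defines the two-stage least squares estimand under heterogeneous effects.

Kline, Saggio and Sølvsten (2020, KSS) estimate $\theta$ without bias by leaving out observations. Kolesár, Min, Wang and Zhang (2026, KMWZ) prove asymptotic normality of the clustered version and give a consistent variance estimator. They close by asking for valid tests with more power. To our knowledge, no sharp limit on the precision of valid procedures is known in this model. The usual theory does not supply one, because the estimation error contains products of errors from different clusters, which no score of (1.1) contains.

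We make three contributions. First, we derive the efficiency bound (2.4). Theorem 3.1 shows that, at almost every fixed $\gamma$, every sequence of statistics behaves like a randomized function of a single normal observation. No valid interval is then shorter than one built on a suitably weighted leave-out estimator. Competing procedures need not be quadratic, unbiased or invariant. Second, Theorem 3.2 gives the sharp local bound for non-Gaussian errors. When $d\asymp n$, this local bound is in general out of reach for a researcher who does not know $\gamma$, and Theorem 3.1 measures the gap. Third, Theorems 4.1 and 4.2 give a feasible interval that has exact asymptotic coverage, is asymptotically no longer than the KMWZ interval, and attains the bound throughout a nonparametric family of covariance models.

Our work connects two literatures. The first studies optimality within restricted classes. Rao (1970), LaMotte (1973) and Kleffe and Pincus (1974) optimize over quadratic unbiased estimators, and our Lemma 2.1 is a calculation of that kind. KMWZ and Mikusheva, Sølvsten and Jing (2025) choose weight matrices of minimum norm. With many instruments and homoskedastic errors, Chioda and Jansson (2009) and Anderson, Kunitomo and Matsushita (2010) restrict attention to invariant procedures. Yap (2024) allows heteroskedasticity and heterogeneous effects, and proves optimality among tests that depend on three leave-out statistics.

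The second literature studies bounds with many nuisance parameters. Pfanzagl (1993) shows that bounds for random effects can fail at fixed effects, and Strasser (1996) shows that such failures are rare. Zhang (2005) gives information bounds for sums of random effects. In these papers each independent unit has its own nuisance parameter, whereas our coefficients may link all clusters. Mixing over many small perturbations, which we use for Theorem 3.2, is familiar from work on nonlinear functionals (Robins et al., 2008; Comminges and Dalalyan, 2013).

## 2 Setup

Stack the data as $Y=\mu+U$, where $\mu=W\gamma$, $W$ has full column rank, and $\Sigma=\mathbb EUU'$. Let $P=W(W'W)^{-1}W'$, $M=I-P$ and
$$A=W(W'W)^{-1}A_0(W'W)^{-1}W',$$
so that $\theta=\theta(\mu)=\mu'A\mu$. For a matrix $X$, write $X_{gh}$ for its blocks, $X_{g\cdot}$ for the rows of cluster $g$, and $\Delta X$ for its block-diagonal part. We use $\|\cdot\|$ for Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $\langle X,Z\rangle=\operatorname{tr}(X'Z)$. The largest cluster has size $n_G$, and $c,C$ denote positive constants.

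Call a symmetric $B$ a *leave-out matrix* if $\Delta B=0$ and $PBP=A$. Then $Y'BY$ is unbiased, with variance
$$v(B)=4\mu'B\Sigma B\mu+2\operatorname{tr}(B\Sigma B\Sigma).\tag{2.1}$$

In Sections 2 and 3 we evaluate precision at $\Sigma=I$, while still requiring validity at other covariance matrices. This covers any positive definite $\Sigma$: premultiply the model by $\Sigma^{-1/2}$ and recompute $P$ and $A$.

### 2.1 A Family of Leave-out Estimators

Fix $\mu_0\in\operatorname{col}(W)$ and a positive semidefinite $K=PKP$, and let $\Pi=\mathcal N(\mu_0,K)$. The coefficients remain fixed parameters. The measure $\Pi$ specifies which sets of them count as negligible. For example, $\mathcal N(0,\tau^2P)$ weights all directions in $\operatorname{col}(W)$ equally.

Put $R=P(I+K)^{-1}$ and $H=P-R=KR$. For symmetric block-diagonal $X$, define
$$\mathcal C(X)=MXM+MXR+RXM,\qquad \mathcal LX=\Delta\,\mathcal C(X).\tag{2.2}$$
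Let $D$ solve $\mathcal LD=\Delta A$, and set
$$B_K=A-\mathcal C(D),\qquad \hat\theta_K=Y'AY-(Y-\mu_0)'\mathcal C(D)(Y-\mu_0).\tag{2.3}$$

**Lemma 2.1.** *Suppose every $M_{gg}$ is invertible.*

*(a) The map $\mathcal L$ is self-adjoint with eigenvalues in $(0,1]$. If $M_{gg}\succeq cI$ and $\|K_{gg}\|\le C$ for all $g$, the eigenvalues exceed a constant $c_1>0$, and $D^{(j)}=\sum_{i=0}^{j-1}(I-\mathcal L)^i\Delta A$ satisfies*
$$\|D^{(j)}\|\le3^j\|A\|,\qquad \|D-D^{(j)}\|_F\le c_1^{-1}(1-c_1)^j\|A\|_F .$$

*(b) The estimator $\hat\theta_K$ is unbiased throughout model (1.1). At $\Sigma=I$, the $\Pi$-average of its variance is*
$$\omega_K^2=4\,\mathbb E_\Pi\|A\mu\|^2+2\|A\|_F^2+2\langle\Delta A,\mathcal L^{-1}\Delta A\rangle.\tag{2.4}$$

*(c) If $\mu_0=0$, then $B_K$ minimizes $\mathbb E_\Pi v(B)$ over leave-out matrices.*

The first term of (2.4) is the Cramér–Rao variance. The second is the cost of having many coefficients. The third, which equals $2\langle A,D\rangle$, is the cost of not knowing the cluster covariances.

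### 2.2 Existing Estimators

Setting $R=0$, the limit as $K$ diverges, gives the correction $MDM$ of Hartley, Rao and Kiefer (1969). In the stacked model, taking $R=0$ for one equation and $R=P$ for the other gives the KMWZ estimator. With singleton clusters, $K=P$ gives $\mathcal C(D)=(MD+DM)/2$ with $D_{ii}=A_{ii}/M_{ii}$, which is the KSS estimator.

**Lemma 2.2.** *With singleton clusters, $M_{ii}>0$ and $\Pi=\mathcal N(0,\tau^2P)$, the average variance of the KSS estimator is at most*
$$\frac{(3+\tau^2)^2}{8(1+\tau^2)}\;\omega_K^2 .$$

The factor is at most $9/8$ when $\tau^2\le3$, or 6.1% in terms of standard errors. No such limit holds in general.

**Remark 2.1.** Let each of many sites have its own intercept, its own slope, and six independent observations with regressor $x=(-1,-1,0,0,1,1)'$. Let $\theta$ be the sum of squared slopes. The KSS weights are $D_{ii}=3x_i^2/28$, so an intercept $a$ adds $3a^2/196$ to the variance. The estimator with $R=0$ exists because all leverages are below $1/2$ (see Remark 3.3), and its variance does not depend on the intercepts. The variance ratio is therefore unbounded, even under homoskedasticity.

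## 3 Efficiency Bounds

### 3.1 The Bound at Almost Every Coefficient Vector

We say that a statement holds *at almost all $\mu$* if there are sets $\mathcal M_n$ with $\Pi(\mathcal M_n)\to1$ such that it holds along every sequence $\mu\in\mathcal M_n$. Write $\omega=\omega_K$.

**Assumption 1.** For some $k_n\in(0,1]$ we have $K\succeq k_nP$, and
$$\|D\|_F=O(\omega),\qquad \|A\|+\|D\|=o(k_n\omega),\qquad \|AKA\|=o(\omega^2).$$

**Remark 3.1.** By Lemma 2.1(a), Assumption 1 holds whenever $M_{gg}\succeq cI$, $K\succeq cP$, $\|K_{gg}\|\le C$ and $\|A\|^2\|K\|=o(\omega^2)$. The first condition is the usual leave-one-cluster-out requirement. For bounded $K$, the last says that no eigenvalue of $A$ is comparable to the standard error. Nothing else is required of $d/n$ or of the number and sizes of the clusters.

We now describe the least favorable path. Let $Q=A+PDP$, and let $K^+$ be the pseudoinverse of $K$. For $\delta\in\mathbb R$, define
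$$\mu_\delta=\mu+\frac\delta\omega\{2A\mu+QK^+(\mu-\mu_0)\},\qquad \mathbb P_{\mu,\delta}=\mathcal N\Big(\mu_\delta,\;I-\frac{2\delta}{\omega}D\Big).\tag{3.1}$$
For large $n$ these laws belong to model (1.1), and $\mathbb P_{\mu,0}=\mathcal N(\mu,I)$.

**Theorem 3.1.** *Under Assumption 1, let $T_n$ be any sequence of statistics with values in $[-\infty,\infty]^p$. The following hold at almost all $\mu$.*

*(a) For every rational $\delta$, $\{\theta(\mu_\delta)-\theta(\mu)\}/\omega\to\delta$.*

*(b) Every subsequence has a further subsequence along which, for every rational $\delta$,*
$$\Big(\frac{T_n-\theta(\mu)}\omega,\ \frac{\hat\theta_K-\theta(\mu)}\omega\Big)\rightsquigarrow(T,Z)\quad\text{under }\mathbb P_{\mu,\delta},$$
*where $Z\sim\mathcal N(\delta,1)$ and the conditional law of $T$ given $Z$ does not depend on $\delta$.*

Call a confidence set $\mathrm{CI}_n$ *valid* if, for every $\delta$ and every $\varepsilon>0$,
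$$\Pi\big\{\mu:\ \mathbb P_{\mu,\delta}(\theta(\mu_\delta)\in\mathrm{CI}_n)<1-\alpha-\varepsilon\big\}\to0 .$$
This is weaker than uniform asymptotic coverage over Gaussian models with cluster covariances near $I$.

**Corollary 3.1.** *Under Assumption 1, each of the following holds at almost all $\mu$.*

*(a) If $[\ell_n,\infty)$ is valid, then for every $x>0$,*
$$\limsup_n\mathbb P_{\mu,0}(\ell_n>\theta-x\omega)\le\Phi(x-z_{1-\alpha}).$$

*(b) If an interval $\mathrm{CI}_n$ is valid, then for every $x<z_{1-\alpha/2}$,*
$$\limsup_n\mathbb P_{\mu,0}(\operatorname{length}(\mathrm{CI}_n)\le2x\omega)<1 .$$

*(c) If $\{T_n-\theta(\mu_\delta)\}/\omega$ has the same limit law on $\mathbb R$ under $\mathbb P_{\mu,\delta}$ for all rational $\delta$, that law is the convolution of $\mathcal N(0,1)$ with another distribution.*

*All three bounds are attained by $\hat\theta_K$ with standard error $\omega$.*

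**Remark 3.2.** Tilting the law of $Y$ by $\hat\theta_K-\theta$ correlates the clusters, and so leaves the model. The proof shows that, at most values of $\mu$, a given statistic cannot distinguish this correlation from the displacement in (3.1). The starting point is the known fact that a diffusion moves a density in the same way as a deterministic flow along its score (see Jordan, Kinderlehrer and Otto, 1998). That fact concerns averages over $\mu$. We show that in high dimension it also holds at almost every individual $\mu$.

### 3.2 Non-Gaussian Errors

Fix a law in model (1.1) with mean $\mu_0$ and $\Sigma=I$. Let $D_0,B_0,\hat\theta_0,\omega_0$ correspond to $K=0$. Let $\mathcal N_n(\eta)$ consist of the laws in the model such that each $Y_g$ has a density in $[1-\eta,1+\eta]$ relative to the fixed law, and $\|B_0(\mu-\mu_0)\|\le\eta\omega_0$.

**Assumption 2.** Both $n_G$ and $\max_g\mathbb E\|U_g\|^4$ are bounded, $M_{gg}\succeq cI$, and
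$$\|A\|\log n+\max_g\|(A\mu_0)_g\|=o(\omega_0).$$

**Theorem 3.2.** *Under Assumption 2, suppose $[\ell_n,\infty)$ has asymptotic coverage at least $1-\alpha$ uniformly over $\mathcal N_n(\eta)$, for some $\eta>0$. Then for every $x>0$,*
$$\limsup_n\ \inf_{\mathbb P\in\mathcal N_n(\eta)}\mathbb P(\ell_n>\theta-x\omega_0)\le\Phi(x-z_{1-\alpha}).$$
*Conversely, $(\hat\theta_0-\theta)/\omega_0\rightsquigarrow\mathcal N(0,1)$ uniformly over $\mathcal N_n(\eta_n)$ whenever $\eta_n\to0$.*

**Remark 3.3.** Thus $\omega_0^2$ plays the role of the bound of Chamberlain (1987), but $\hat\theta_0$ uses $\mu_0$. To see what ignorance of $\mu_0$ costs, write $\langle A,D\rangle=\max_X\{2\langle A,X\rangle-\langle X,\mathcal LX\rangle\}$ and take $X=D_0$. This gives
$$\langle A,D\rangle\ge\langle A,D_0\rangle+2\operatorname{tr}(D_0MD_0H).$$
In Remark 2.1, $MD_0P\ne0$, since $D_0$ is not a multiple of the identity. With $K=\tau^2P$ the gap is then a fixed fraction of $\omega^2$, so by Corollary 3.1 a valid procedure can reach the local bound only on a negligible set.

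The gap vanishes if $\lambda_n=\max_g\|P_{gg}\|\to0$. Indeed, $\langle X,\mathcal LX\rangle\ge\|MXM\|_F^2\ge(1-2\lambda_n)\|X\|_F^2$, and $A_{gg}=P_{g\cdot}A_{g\cdot}'$ gives $\|\Delta A\|_F^2\le\lambda_n\|A\|_F^2$.

## 4 Feasible Inference

We now drop the normalization $\Sigma=I$. We compute several leave-out estimators and combine them using their estimated covariance matrix.

### 4.1 Leave-three-folds-out Variance Estimator

Split the clusters into $L$ folds. Let the diagonal matrix $I_p$ select fold $p$. For a set $S$ of folds, let $I_{-S}$ select the remaining folds, and put
$$M_{-S}=I-W(W'I_{-S}W)^{-1}W'I_{-S}.$$
Define $\hat v(B)=4\hat V_1-2\hat V_2$, where $p,q,r$ run over all folds and
$$\hat V_1=\sum_{p,q,r}\sum_{g\in p}\{Y_g'(BI_qY)_g\}\{(M_{-pqr}Y)_g'(BI_rY)_g\},$$
$$\hat V_2=\sum_{p,q,r}\sum_{g\in p,\,h\in q}\{Y_g'B_{gh}(M_{-pqr}Y)_h\}\{(M_{-pq}I_rY)_g'B_{gh}Y_h\}.$$
This is the construction of Anatolyev and Sølvsten (2023), Yap (2024) and KMWZ, with folds left out in place of clusters.

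Given nonrandom leave-out matrices $B_1,\dots,B_J$, write $B(w)=\sum_jw_jB_j$. Let $\hat w$ minimize $\hat v(B(w))$ over the unit simplex, and set
$$\hat\theta=Y'B(\hat w)Y,\qquad\hat\omega^2=|\hat v(B(\hat w))| .$$

**Assumption 3.**

1. $\Sigma_g\succeq cI$. For some $\rho_n\ge1$, $\mathbb V f(U_g)\le\rho_n\mathbb E\|\nabla f(U_g)\|^2$ for every $g$ and every polynomial $f$ of degree at most two.
2. $L$ is fixed, and $W'I_{-S}W\succeq cW'W$ whenever $|S|\le3$.
3. Let $\sigma_n^2=\|A\|_F^2+\|A\mu\|^2$, $\beta_n=\max_j\|B_j\|$,
$$\zeta_g=\max_{j,p}\{\|(B_j)_{g\cdot}\|_F^2+\|(B_jI_p\mu)_g\|^2\},\qquad m_n=\rho_nn_G+\max_{p,q,r,\ g\in p}\|(M_{-pq}I_r\mu)_g\|^2 .$$
Then $J^4\rho_nm_n^3\sum_g\zeta_g(\zeta_g+\beta_n^2)=o(\sigma_n^4)$.

**Remark 4.1.** For Gaussian errors, the inequality in part 1 holds with $\rho_n=\max(1,\|\Sigma\|)$. Given $\Sigma_g\succeq cI$, it always holds with $\rho_n=C\max_g\mathbb E\|U_g\|^4$. To see this, take $f(u)=a'u+u'Xu$ with $X$ symmetric. Then $\mathbb Vf\le2a'\Sigma_ga+2\|X\|_F^2\mathbb E\|U_g\|^4$, while $\mathbb E\|\nabla f\|^2\ge\|a\|^2+4c\|X\|_F^2$. Part 3 says that no cluster is too influential. We have not optimized its exponents.

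**Remark 4.2.** Part 2 is stronger than the leave-three-clusters-out condition, but it allows sparse networks. In a two-period wage model in first differences, $W$ is the incidence matrix of the mobility graph with one column dropped. Suppose the graph has bounded degrees, has edge expansion $c_0>0$, and stays connected when any three edges are removed.

Fix an integer $t\ge6/c_0$. Use boundedly many folds so that edges in one fold are more than $2t$ apart, and delete any three folds. A connected set of at most $t$ firms keeps a boundary edge, because its boundary edges lie in distinct folds. A connected set of $N>t$ firms loses at most $3N/t$ boundary edges. The remaining graph is therefore an expander, and Cheeger's inequality gives part 2.

**Theorem 4.1.** *Along any sequence of laws satisfying Assumption 3,*
$$\frac{\hat\theta-\theta}{\hat\omega}\rightsquigarrow\mathcal N(0,1),\qquad\frac{\hat\omega^2}{\min_wv(B(w))}\overset p\longrightarrow1 .$$

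In particular, if the symmetrized KMWZ matrix is a candidate, then $\hat\theta\pm z_{1-\alpha/2}\hat\omega$ is asymptotically no longer than their interval.

### 4.2 Attaining the Bound

Let $\mathcal F_n$ be a family of pairs $(\Sigma,K)$, with $\Sigma$ block diagonal, $cI\preceq\Sigma\preceq CI$ and $cP\preceq K\preceq CP$. Suppose it is covered by $n^{o(1)}$ operator-norm balls of radius $o(1)$ with centers in $\mathcal F_n$. This allows Lipschitz parametric families. It also allows variances that range over a Hölder ball of functions of a few bounded covariates.

Each center yields one candidate, in three steps.

1. Standardize the model by that center's $\Sigma$, and form $\tilde B=A-\mathcal C(D^{(j)})$ with $j=\lceil\log\log n\rceil$.
2. Subtract $(M\Gamma+\Gamma'M)/2$, where $\Gamma$ is block diagonal with blocks $M_{gg}^{-1}\tilde B_{gg}$. This makes the diagonal blocks exactly zero.
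3. Multiply on both sides by $\Sigma^{-1/2}$ to return to the original units.

Add the symmetrized KMWZ matrix to the list.

**Theorem 4.2.** *Suppose Assumption 3.2 holds and $n_G^4n^{\varepsilon}\|A\|^2\le\|A\|_F^2$ for some $\varepsilon>0$. Take any sequence $(\Sigma,K)\in\mathcal F_n$, let $\Pi=\mathcal N(0,K)$, and compute $\omega_K$ in the model standardized by $\Sigma$. Then Assumption 1 holds, and $\hat\theta\pm z_{1-\alpha/2}\hat\omega$ is valid. At almost all $\mu$,*
$$\frac{\hat\theta-\theta}{\omega_K}\rightsquigarrow\mathcal N(0,1),\qquad\frac{\hat\omega}{\omega_K}\overset p\longrightarrow1,$$
*for Gaussian errors with covariance $\Sigma$, and for any other errors with this covariance and bounded $\rho_n$.*

### 4.3 Practical Guidance

The family $\mathcal F_n$ affects precision only, since Theorem 4.1 does not require it to be correct. A natural choice varies the intracluster correlation and the signal variance of each group of coefficients.

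The results have three limits. They do not cover designs in which a few eigenvalues of $A$ make the estimator non-normal. They do not give the power envelope for a null on the boundary of the range of $\theta$, such as the hypothesis that all effects are zero. Finally, Theorem 3.1 assumes Gaussian errors. For another error law, $\omega_K$ remains attainable, but the only lower bound we prove is $\omega_0$.

# Appendix

We write $\nu=\mu-\mu_0$. We repeatedly use the Gaussian Poincaré inequality in the following form: if $x$ is Gaussian with covariance $S$ and $X$ is symmetric, then $\mathbb V(x'Xx)\le4\|S\|\,\mathbb E\|Xx\|^2$.

## A Proof of Lemmas 2.1 and 2.2

Write $B=B_K$. For symmetric $X$ we have $X-\mathcal C(X)=PXP+HXM+MXH$. In particular,
$$B+D=Q+HDM+MDH.\tag{A.1}$$

**Lemma 2.1(a).** Self-adjointness is immediate, and
$$\langle X,\mathcal LX\rangle=\operatorname{tr}\{XMX(M+2R)\}\le\|MXM\|_F^2+2\|PXM\|_F^2\le\|X\|_F^2 .$$
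For $e\in(0,1]$,
$$M+2R\succeq(I+K)^{-1}\succeq e(I+eK)^{-1}\succeq e(I-eK).$$
Since $0\preceq XMX\preceq X^2$ and $X^2$ is block diagonal,
$$\langle X,\mathcal LX\rangle\ge e\Big\{\min_g\lambda_{\min}(M_{gg})-e\max_g\|K_{gg}\|\Big\}\|X\|_F^2 .$$
A small $e$ gives the eigenvalue bounds. The Frobenius bound follows by summing a geometric series. The operator bound follows from $\|(I-\mathcal L)X\|\le\|X-\mathcal C(X)\|\le3\|X\|$.

**Lemma 2.1(b).** Because $M\nu=0$,
$$\hat\theta_K-\theta=2b'U+U'BU,\qquad b=A\mu-MDR\nu=A\mu_0+B\nu.\tag{A.2}$$
Since $\Delta B=0$, this has mean zero, and its variance at $\Sigma=I$ is $4\|b\|^2+2\|B\|_F^2$. By orthogonality,
$$\|b\|^2=\|A\mu\|^2+\|MDR\nu\|^2,\qquad\|B\|_F^2=\|A\|_F^2+\|MDM\|_F^2+2\|RDM\|_F^2 .$$
Average over $\Pi$ and use $R^2+RKR=R$. The terms involving $D$ add up to $2\langle D,\mathcal LD\rangle$, which proves (2.4).

**Lemma 2.1(c).** The objective $2\operatorname{tr}B^2+4\operatorname{tr}(BKB)$ is convex, with gradient $4(B+KB+BK)$. By (A.1) and $KB=KA-HDM$,
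$$B+KB+BK=(Q+KA+AK)-D .$$
This is orthogonal to every $X$ with $PXP=0$ and $\Delta X=0$.

**Lemma 2.2.** A leave-out matrix $A+X$ has average variance $(2+4\tau^2)\|A\|_F^2+2q_\tau(X)$, where
$$q_\tau(X)=\|MXM\|_F^2+2(1+\tau^2)\|MXP\|_F^2 .$$
Let $X_\tau$ minimize $q_\tau$ over the affine set of admissible $X$, so that $X_1$ gives the KSS estimator. In the inner product $(\cdot,\cdot)$ defined by $q_1$, write $q_\tau(X)=(X,TX)$, where $T$ has eigenvalues $1$ and $\chi=(1+\tau^2)/2$. Optimality of $X_1$ and Cauchy–Schwarz give
$$(X_1,X_1)^2=(X_1,X_\tau)^2\le(X_1,T^{-1}X_1)\,q_\tau(X_\tau).$$
Kantorovich's inequality states that $(X,TX)(X,T^{-1}X)\le\frac{(1+\chi)^2}{4\chi}(X,X)^2$. Hence $q_\tau(X_1)\le\frac{(1+\chi)^2}{4\chi}q_\tau(X_\tau)$. ∎

## B Proof of Theorem 3.1

Fix $\delta$, on which constants may depend. Put $B=B_K$, $t=\delta/\omega$ and $\epsilon_n=(\|A\|+\|D\|)/\omega=o(k_n)$.

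Let $f$ be a $C^1$ map of $\operatorname{col}(W)$ into itself whose Jacobian $\nabla f$ has polynomial growth. Set $\nabla^*f=\nu'K^+f-\operatorname{tr}\nabla f$. The isometry for the Gaussian divergence (Nualart, 2006, Proposition 1.3.1) reads
$$\mathbb E_\Pi(\nabla^*f)^2=\mathbb E_\Pi f'K^+f+\mathbb E_\Pi\operatorname{tr}\{(\nabla f)^2\}\le k_n^{-1}\mathbb E_\Pi\|f\|^2+\mathbb E_\Pi\|\nabla f\|_F^2.\tag{B.1}$$

**Step 1: The variance and the shift in $\theta$.** Under $\Pi$, the covariance matrices of $A\mu$ and $MDR\nu$ have norms at most $\|AKA\|$ and $\|D\|^2$. Both are $o(\omega^2)$. By the Poincaré inequality, in $\Pi$-probability,
$$\frac{\|A\mu\|^2-\mathbb E_\Pi\|A\mu\|^2}{\omega^2}\to0,\qquad\frac{4\|b\|^2+2\|B\|_F^2}{\omega^2}\to1.\tag{B.2}$$
With $a=2A\mu+QK^+\nu$,
$$\theta(\mu_\delta)-\theta(\mu)=t\{4\|A\mu\|^2+2\langle A,Q\rangle+2\nabla^*(QA\mu)\}+t^2a'Aa .$$
Here $\langle A,Q\rangle=\|A\|_F^2+\langle A,D\rangle$. By (B.1), the second moment of $\nabla^*(QA\mu)$ is at most $C\|Q\|^2\omega^2/k_n=o(\omega^4)$. Also $\mathbb E_\Pi\|a\|^2\le C\omega^2/k_n$, so $\mathbb E_\Pi|t^2a'Aa|\le C\|A\|/k_n=o(\omega)$. Comparison with (2.4) gives
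$$\{\theta(\mu_\delta)-\theta(\mu)\}/\omega\to\delta\quad\text{in }\Pi\text{-probability}.\tag{B.3}$$

**Step 2: Exchanging the shift for correlation between clusters.** Let $\tilde{\mathbb P}_{\mu,\delta}=\mathcal N(\mu+2tb,\ I+2tB)$. Let $\phi(y,\vartheta)$ be measurable in $y$ and $C^1$ in $\vartheta$, with $|\phi|\le1$ and $|\partial_\vartheta\phi|\le1/\omega$. We claim that
$$\big\|\mathbb E_{\mu,\delta}\,\phi(Y,\theta(\mu))-\tilde{\mathbb E}_{\mu,\delta}\,\phi(Y,\theta(\mu))\big\|_{L^2(\Pi)}\le C\epsilon_n/k_n.\tag{B.4}$$

Put $F=Q+2HDM$. By (A.1) and $HK^+=R$,
$$PF=F,\qquad F+F'=2(B+D),\qquad\mu_\delta-tF'K^+\nu=\mu+2tb .$$
Moreover $\|tF\|\le C\epsilon_n$ and $\|tF\|_F\le C$. For $s\in[0,1]$, let
$$m_s=\mu_\delta-stF'K^+\nu,\qquad S_s=I-2tD+st(F+F').$$
The laws $\mathcal N(m_s,S_s)$ join $\mathbb P_{\mu,\delta}$ to $\tilde{\mathbb P}_{\mu,\delta}$, and $S_s\succeq I/2$ for large $n$.

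Define $u(m,S,\vartheta)=\mathbb E\phi(m+S^{1/2}\xi,\vartheta)$ with $\xi\sim\mathcal N(0,I)$. Its derivatives in $m$ are
$$\nabla u=S^{-1/2}\mathbb E[\phi\xi],\qquad\nabla^2u=S^{-1/2}\mathbb E[\phi(\xi\xi'-I)]S^{-1/2}.$$
Bessel's inequality for Hermite polynomials gives the dimension-free bounds
$$\|\nabla u\|\le C,\qquad\|\nabla^2u\|_F\le C,\qquad\|\partial_\vartheta\nabla u\|\le C/\omega.\tag{B.5}$$
From now on, evaluate $u$ at $(m_s,S_s,\theta(\mu))$. The heat equation gives
$$\frac{du}{ds}=t\operatorname{tr}(F\nabla^2u)-t\,\nu'K^+F\nabla u .$$

Consider $f=tF\nabla u$ as a function of $\mu$. It takes values in $\operatorname{col}(W)$, and
$$\nabla f=tF\{\nabla^2u\,(P+N_s)+2(\partial_\vartheta\nabla u)\mu'A\},\qquad N_s=t(2A+QK^+-sF'K^+),$$
where $\|N_s\|\le C\epsilon_n/k_n$. Since $PF=F$, we have $\operatorname{tr}(F\nabla^2u\,P)=\operatorname{tr}(F\nabla^2u)$. Therefore
$$\frac{du}{ds}=-\nabla^*f-t\operatorname{tr}(F\nabla^2u\,N_s)-2t\mu'AF\,\partial_\vartheta\nabla u .$$

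We bound the three terms using (B.5) and $\mathbb E_\Pi\|A\mu\|^2\le\omega^2$.

- We have $\|f\|\le C\epsilon_n$ and $\|\nabla f\|_F\le C\epsilon_n(1+\|A\mu\|/\omega)$. By (B.1), the first term has $L^2(\Pi)$ norm at most $C\epsilon_n/\sqrt{k_n}$.
- The second is bounded by $\|tF\|_F\|\nabla^2u\|_F\|N_s\|\le C\epsilon_n/k_n$.
- The third is bounded by $C\epsilon_n\|A\mu\|/\omega$.

Integrating over $s$ proves (B.4).

**Step 3: The exceptional set.** Let $\Psi$ be the countable set of polynomials with rational coefficients in $\tanh x_1,\dots,\tanh x_{p+1}$. It is dense in the continuous functions on $[-\infty,\infty]^{p+1}$. For $\psi\in\Psi$, (B.4) applies to a constant multiple of
$$\phi(y,\vartheta)=\psi\big(\{T_n(y)-\vartheta\}/\omega,\ \{\hat\theta_K(y)-\vartheta\}/\omega\big).$$
As $\psi$ and the rational $\delta$ vary, (B.2)–(B.4) give countably many errors $e_{n,i}(\mu)$, each tending to zero in $\Pi$-probability. Put
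$$e_n=\sum_i2^{-i}\min(|e_{n,i}|,1),\qquad\mathcal M_n=\{\mu: e_n\le(\mathbb E_\Pi e_n)^{1/2}\}.$$
Then $\Pi(\mathcal M_n)\to1$, and every error vanishes along every sequence $\mu\in\mathcal M_n$. This proves (a).

**Step 4: The limit.** Fix such a sequence, and let $Z_n=\{\hat\theta_K-\theta(\mu)\}/\omega$. Using (A.2), $\operatorname{tr}B=0$, $\|tB\|\to0$ and (B.2),
$$\log\mathbb E_{\mu,0}e^{\delta Z_n}=-\tfrac12\log\det(I-2tB)+2t^2b'(I-2tB)^{-1}b\to\delta^2/2\tag{B.6}$$
for every real $\delta$. So $Z_n\rightsquigarrow\mathcal N(0,1)$ under $\mathbb P_{\mu,0}$, and $e^{\delta Z_n}$ is uniformly integrable.

The probability measure proportional to $e^{\delta Z_n}d\mathbb P_{\mu,0}$ is
$$\mathcal N\big(\mu+2t(I-2tB)^{-1}b,\ (I-2tB)^{-1}\big).$$
Its mean and covariance differ from those of $\tilde{\mathbb P}_{\mu,\delta}$ by $O(\|tB\|\|tb\|)$ and $O(\|tB\|\|tB\|_F)$, in Euclidean and Frobenius norm. Both vanish, so by Pinsker's inequality the total variation distance vanishes.

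By compactness, every subsequence has a further subsequence along which the pair in (b) converges under $\mathbb P_{\mu,0}$ to some $(T,Z)$. Along it, for every $\psi\in\Psi$ and rational $\delta$,
$$\mathbb E_{\mu,\delta}\psi=\tilde{\mathbb E}_{\mu,\delta}\psi+o(1)=\frac{\mathbb E_{\mu,0}[\psi e^{\delta Z_n}]}{\mathbb E_{\mu,0}e^{\delta Z_n}}+o(1)\to\mathbb E\big[\psi(T,Z)e^{\delta Z-\delta^2/2}\big].$$
Under the limiting measure, $Z\sim\mathcal N(\delta,1)$ and the law of $T$ given $Z$ is unchanged. ∎

## C Proof of Corollary 3.1

Add the coverage shortfalls at rational $\delta$ to the errors in Step 3. It suffices to argue along the subsequences of Theorem 3.1(b). Write $\mathbb P_\delta$ for the limit laws.

**(a)** Take $T_n=\ell_n$. Validity, Theorem 3.1(a) and the portmanteau theorem give $\mathbb P_\delta(T>\delta)\le\alpha$. For rational $x'>x$, apply the Neyman–Pearson lemma to $\delta=-x'$ against $\delta=0$:
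$$\mathbb P_0(T\ge-x)\le\mathbb P_0(T>-x')\le\Phi(x'-z_{1-\alpha}).$$
Let $x'\downarrow x$.

**(b)** Suppose the probability tends to one along a subsequence, and let $T_n$ be the pair of endpoints. Under $\mathbb P_0$, the limit lies in the closure of $\{(t_1,t_2):0\le t_2-t_1\le2x\}$. The same holds under each $\mathbb P_\delta$, by absolute continuity. Validity gives $\mathbb P_\delta(T_1\le\delta\le T_2)\ge1-\alpha$, and both endpoints are finite on this event.

The midpoint $\bar T$, set to zero when infinite, therefore satisfies $\mathbb P_\delta(|\bar T-\delta|\le x)\ge1-\alpha$. This extends from rational to real $\delta$ by taking limits. But every randomized estimator based on $Z\sim\mathcal N(\delta,1)$ has $\inf_\delta\mathbb P_\delta(|\bar T-\delta|\le x)\le2\Phi(x)-1$ (van der Vaart, 1998, Proposition 8.6). Hence $x\ge z_{1-\alpha/2}$.

**(c)** The law of $T-\delta$ under $\mathbb P_\delta$ is the same for all rational $\delta$, and by continuity for all real $\delta$. The error of such an estimator of a normal mean is $\mathcal N(0,1)$ convolved with another law (van der Vaart, 1998, Proposition 8.4).

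Attainment follows because, by Theorem 3.1, $\{\hat\theta_K-\theta(\mu_\delta)\}/\omega\rightsquigarrow\mathcal N(0,1)$ under $\mathbb P_{\mu,\delta}$. Any given real $\delta$ may be adjoined to the rationals in that theorem. ∎

## D Proof of Theorem 3.2

Write $\omega=\omega_0$ and $Q=A+PD_0P$. Here $H=0$, so (A.1) shows that $B_0=Q-D_0$ is $Q$ with its diagonal blocks removed. Lemma 2.1(b) and its proof give
$$\omega^2=4\|A\mu_0\|^2+2\|B_0\|_F^2=4\|A\mu_0\|^2+2\langle A,Q\rangle .$$
Since $\|(I-\mathcal L)X\|=\|\Delta(PXP)\|\le(1-c)\|X\|$, the matrices $D_0$, $Q$ and $B_0$ have norm $O(\|A\|)$.

For the converse, note that on $\mathcal N_n(\eta_n)$ the cluster covariances tend to $I$ and the fourth moments stay bounded. Apply Lemma G.2 and Remark 4.1 to (A.2), where $\|b-A\mu_0\|\le\eta_n\omega$. We turn to the lower bound.

**Step 1: Perturbations.** Choose $k_n$ and $r_n\to0$, with $r_n\ge1/n$, such that
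$$\|A\|/\omega=o(k_n),\qquad k_n\log n=o(r_n^2),\qquad\max_g\|(A\mu_0)_g\|/\omega=o(r_n).$$
Let $U_g=Y_g-\mu_{0,g}$ and $\bar U_g=U_g1\{\|U_g\|\le r_n^{-1/2}\}$. With expectations under the fixed law, put
$$\xi_g=(\mathbb E\bar U_g\bar U_g')^{-1}(\bar U_g-\mathbb E\bar U_g).$$
Then $\mathbb E\xi_g=0$, $\mathbb EU_g\xi_g'=I$ and $\|\xi_g\|\le Cr_n^{-1/2}$.

Let $\mathcal G=\{\nu\in\operatorname{col}(W):\max_g\|\nu_g\|<r_n\}$. For $\nu\in\mathcal G$, the density $\prod_g(1+\nu_g'\xi_g)$ defines a law $\mathbb P_\nu$ in the model with mean $\mu_0+\nu$.

Fix $\delta>0$. For $\tau\in[0,\delta]$, draw
$$\nu\sim\mathcal N(2\tau A\mu_0/\omega,\ k_nP+2\tau Q/\omega).$$
For large $n$, this covariance lies between $0$ and $2k_nP$, and $\nu\notin\mathcal G$ has probability at most $n^{-10}$. Also $\mathbb E\|B_0\nu\|^2=o(\omega^2)$, so $\mathbb P_\nu\in\mathcal N_n(\eta)$ with probability tending to one.

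Put $\theta_1=\theta(\mu_0)+k_n\operatorname{tr}A$. Then $\theta(\mu_0+\nu)$ has mean $\theta_1+\tau\omega+O(\|A\|)$ and variance $O(k_n\omega^2)$. Hence
$$\{\theta(\mu_0+\nu)-\theta_1\}/\omega\overset p\longrightarrow\tau.\tag{D.1}$$

**Step 2: A differential inequality for power.** Let $\chi$ be a smooth map that is the identity on the ball of radius $r_n$ and is bounded by $2r_n$, with first two derivatives $O(1/r_n)$. For a test $\phi$, define
$$u(\nu)=\mathbb E\Big[\phi\prod_g\{1+\chi(\nu_g)'\xi_g\}\Big],\qquad\pi(\tau)=\mathbb E\,u(\nu).$$
The heat equation gives
$$\pi'(\tau)=\omega^{-1}\mathbb E\{2\mu_0'A\nabla u+\langle Q,\nabla^2u\rangle\}.$$
All first and second partial derivatives of $u$ are $O(n)$, so the complement of $\mathcal G$ contributes $o(1)$.

Near points of $\mathcal G$, $u$ is affine in each $\nu_g$, so $\nabla^2u$ has zero diagonal blocks. The integrand there equals $\mathbb E_\nu[\phi Z_\nu]$, where
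$$Z_\nu=(2\mu_0'A\tilde\xi+\tilde\xi'B_0\tilde\xi)/\omega,\qquad\tilde\xi_g=\xi_g/(1+\nu_g'\xi_g).$$
Under $\mathbb P_\nu$, the $\tilde\xi_g$ are independent and centered, with covariances tending to $I$ and bounded fourth moments. By Lemma G.2, $Z_\nu\rightsquigarrow\mathcal N(0,1)$ uniformly over $\mathcal G$. Its second moment is bounded, so it also converges in the Wasserstein-1 distance.

For every $z$ we have $\mathbb E_\nu[\phi Z_\nu]\le z\,u(\nu)+\mathbb E_\nu(Z_\nu-z)_+$. Minimizing over $z$ bounds the integrand by $\mathcal I(u(\nu))+o(1)$, where $\mathcal I=\Phi'\circ\Phi^{-1}$. Since $\mathcal I$ is concave and nonnegative,
$$\pi'(\tau)\le\mathcal I(\pi(\tau))+o(1),$$
uniformly in $\tau$. Thus $\Phi^{-1}(\pi)$ has slope at most $1+o(1)$ while $\pi$ lies in any fixed compact subset of $(0,1)$. Consequently, $\pi(0)\le\alpha+o(1)$ implies $\pi(\delta)\le\Phi(\delta-z_{1-\alpha})+o(1)$.

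**Step 3: Conclusion.** Take $\phi=1\{\ell_n>\theta_1+\varepsilon\omega\}$ and $\delta=x+2\varepsilon$. Coverage and (D.1) give $\pi(0)\le\alpha+o(1)$. At $\tau=\delta$, (D.1) shows that $\ell_n>\theta-x\omega$ implies $\phi=1$, for a set of $\nu$ with probability tending to one. The infimum in the theorem is therefore at most $\pi(\delta)+o(1)$. Let $\varepsilon\downarrow0$. ∎

## E Proof of Theorem 4.1

In Steps 1 and 2, $B$ denotes any of the matrices $B_j\pm B_k$.

**Step 1: Expectation.** Fix $S=\{p,q,r\}$. For a cluster $g$ in $S$, the residual $(M_{-S}Y)_g$ equals $U_g$ plus a centered function of clusters outside $S$. All other factors of a summand depend only on clusters in $S$. We may therefore replace $M_{-S}Y$ by $U$ when taking expectations.

Summing over folds and using $B_{gg}=0$ gives
$$\mathbb E\hat V_1=\sum_g\mathbb E\{U_g'(BY)_g\}^2=\mu'B\Sigma B\mu+\operatorname{tr}(B\Sigma B\Sigma).$$
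In $\hat V_2$, the sum over $r$ then produces $(M_{-pq}Y)_g$, which may likewise be replaced by $U_g$. Hence
$$\mathbb E\hat V_2=\sum_{g\ne h}\mathbb E\big[(Y_g'B_{gh}U_h)(U_g'B_{gh}Y_h)\big]=\operatorname{tr}(B\Sigma B\Sigma).$$
It follows that $\mathbb E\hat v(B)=v(B)$.

**Step 2: Variance.** For fixed $p,q,r$, the inner sums have the forms
$$\sum_g(y_g'x_g)(\tilde y_g'\tilde x_g)\qquad\text{and}\qquad\sum_{g\ne h}(y_g'B_{gh}z_h)(\tilde y_g'B_{gh}\tilde z_h).$$
Here $x=BI_qY$ and $\tilde x=BI_rY$. Each of $y,\tilde y,z,\tilde z$ is one of $Y$, $M_{-S}Y$ and $M_{-pq}I_rY$. By Assumption 3.2, these three are images of $Y$ under matrices of bounded norm.

In the first sum, $(y_g,\tilde y_g)$ depends on $g$ and on clusters outside $S$, while $(x_g,\tilde x_g)$ depends on the other clusters in $S$. In the second, $(z_h,\tilde z_h)$ depends on $h$ and on clusters outside $S$, while $(y_g,\tilde y_g)$ depends on $g$ and, if $r\notin\{p,q\}$, on fold $r$. The two pairs in each summand thus involve disjoint clusters. So both sums have degree at most two in each cluster, and Lemma G.1 bounds their variances by $\rho_n$ times the expected squared norm of their gradients.

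For a fixed matrix $T$, Lemma G.1 also gives
$$\mathbb E\|Ty_g\|^4\le Cm_n^2\|T\|_F^4,\qquad\mathbb E\|y_g\|^4\le Cm_n^2,\qquad\mathbb E\|x_g\|^4\le C\rho_n^2\zeta_g^2 .$$
The same bounds hold for $\tilde y,z,\tilde z$ and for $\tilde x$, respectively.

Apply the chain rule and condition on one of the two pairs. In the first sum, differentiating through $y$ contributes at most
$$C\sum_g\mathbb E\big[\|x_g\|^2(\tilde y_g'\tilde x_g)^2\big]\le Cm_n\rho_n^2\sum_g\zeta_g^2 .$$
Differentiating through $x$ contributes at most
$$C\beta_n^2\sum_g\mathbb E\big[\|y_g\|^2(\tilde y_g'\tilde x_g)^2\big]\le C\beta_n^2m_n^2\rho_n\sum_g\zeta_g .$$

In the second sum, the derivative in $y_g$ is $T_g\tilde y_g$, where $T_g=\sum_h(B_{gh}z_h)(B_{gh}\tilde z_h)'$ is independent of $\tilde y_g$. The triangle and Cauchy–Schwarz inequalities give
$$(\mathbb E\|T_g\|_F^2)^{1/2}\le Cm_n\sum_h\|B_{gh}\|_F^2\le Cm_n\zeta_g .$$
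The contribution is therefore at most $Cm_n^3\sum_g\zeta_g^2$. The remaining factors in each sum enter symmetrically. Since $\rho_n\le m_n$ and $L$ is fixed,
$$\mathbb V\hat v(B)\le C\rho_nm_n^3\sum_g\zeta_g(\zeta_g+\beta_n^2)=o(\sigma_n^4/J^4).\tag{E.1}$$

**Step 3: Estimated weights.** Write $v(B(w))=w'Vw$ and $\hat v(B(w))=w'\hat Vw$, with $V$ and $\hat V$ symmetric. By polarization and (E.1),
$$e_n:=\max_{j,k}|\hat V_{jk}-V_{jk}|=o_p(\sigma_n^2/J).$$
On the simplex, $PB(w)P=A$. Hence $\|B(w)\|_F\ge\|A\|_F$ and $\|B(w)\mu\|\ge\|A\mu\|$, which gives $w'Vw\ge c\sigma_n^2$. This proves the claim about $\hat\omega^2$.

Let $w^*$ minimize $w'Vw$ over the simplex. Its first-order condition gives
$$(\hat w-w^*)'V(\hat w-w^*)\le\hat w'V\hat w-w^{*\prime}Vw^*\le2e_n .$$
The vector $X=(Y'B_jY-\theta)_{j\le J}$ has mean zero and covariance $V$. So it lies in the range of $V$, and $\mathbb EX'V^+X\le J$. Therefore
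$$|(\hat w-w^*)'X|^2\le2e_n\,X'V^+X=o_p(\sigma_n^2).$$
Finally, Assumption 3.3 implies the condition of Lemma G.2 for $B=B(w^*)$ and $b=B\mu$, because $\|b_g\|^2\le L^2\zeta_g$ and $\|B\|^4\le\beta_n^2\sum_g\zeta_g$. ∎

## F Proof of Theorem 4.2

Standardizing by a $\Sigma$ in the family changes $\|A\|$, $\|A\|_F$, the bounds on $K$, and the constant in Assumption 3.2 by bounded factors only. That assumption implies $M_{gg}\succeq cI$. Remark 3.1 then gives Assumption 1.

By Lemma 2.1(a), every candidate satisfies $\|B_j\|\le n^{o(1)}\|A\|$ and $\|B_j\|_F\le C\|A\|_F$. The candidate built from a center is within $o(\|A\|_F)$ of that center's optimal matrix in Frobenius norm.

**Validity.** Fix $\delta$. In the original units, $\mu_\delta$ is centered Gaussian under $\Pi$, with covariance of bounded norm. For any matrix $T$, we thus have $\|T\mu_\delta\|^2\le C\|T\|_F^2\log n$ outside a set of probability $n^{-3}$. By a union bound, with $\Pi$-probability tending to one, the quantities in Assumption 3.3 evaluated at $\mu_\delta$ satisfy
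$$m_n\le Cn_G\log n,\qquad\max_g\zeta_g\le n^{o(1)}n_G\|A\|^2,\qquad\sum_g\zeta_g\le n^{o(1)}\|A\|_F^2 .$$
The left side of Assumption 3.3 is then at most $n^{o(1)}n_G^4\|A\|^2\|A\|_F^2=o(\sigma_n^4)$. So Theorem 4.1 applies under $\mathbb P_{\mu,\delta}$, which proves validity. At $\delta=0$ it also applies to the other error laws in the statement.

**Length.** Let $\bar v(B)=4\operatorname{tr}(B\Sigma BK)+2\operatorname{tr}(B\Sigma B\Sigma)$. This is of exact order $\|B\|_F^2$, and it changes by $o(\|B\|_F^2)$ when $(\Sigma,K)$ moves by $o(1)$ in operator norm. By Lemma 2.1(c), the candidate from the nearest center satisfies $\bar v(B_j)\le(1+o(1))\omega_K^2$.

Since $\|B_j\|=o(\|A\|_F)$, the Poincaré inequality gives $v(B_j)/\bar v(B_j)\to1$ in $\Pi$-probability. Hence $\min_wv(B(w))\le(1+o(1))\omega_K^2$ at almost all $\mu$. Corollary 3.1(b), applied to our interval under Gaussian errors, gives the reverse inequality. As $v$ depends on the error law only through $\Sigma$, Theorem 4.1 completes the proof. ∎

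## G Technical Lemmas

**Lemma G.1.** *Under Assumption 3.1, $\mathbb Vf(U)\le\rho_n\mathbb E\|\nabla f(U)\|^2$ for every polynomial $f$ of degree at most two in each cluster. Moreover, for any vector $a$ and matrix $T$,*
$$\mathbb E\|a+TU\|^4\le C(\|a\|^2+\rho_n\|T\|_F^2)^2 .$$

*Proof.* The Efron–Stein inequality states that $\mathbb Vf\le\sum_g\mathbb E\,\mathbb V(f\mid U_h,\ h\ne g)$. Apply the assumption to each conditional variance. Linear $f$ gives $\Sigma\preceq\rho_nI$, so $\mathbb E\|TU\|^2\le\rho_n\|T\|_F^2$. Taking $f=\|TU\|^2$ gives $\mathbb Vf\le4\rho_n^2\|T\|_F^4$. ∎

**Lemma G.2.** *Under Assumption 3.1, let $B$ be symmetric with $\Delta B=0$, and let $X=2b'U+U'BU$ have variance $v>0$. If*
$$\rho_n^4\Big\{\sum_g(\|b_g\|^2+\|B_{g\cdot}\|_F^2)^2+\|B\|^4\Big\}=o(v^2),$$
*then $X/\sqrt v\rightsquigarrow\mathcal N(0,1)$.*

*Proof.* We use the replacement argument of Rotar' (1979). Replace the $U_g$ one at a time by Gaussian vectors with the same covariances. These also satisfy Assumption 3.1.

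At step $g$, the part of $X$ that involves $U_g$ is $X_g=2U_g'(b+BU)_g$, where $(b+BU)_g$ is independent of $U_g$. For a test function with three bounded derivatives, Taylor's formula bounds the total change in expectation by $Cv^{-3/2}\sum\mathbb E|X_g|^3$. The sum runs over the versions of $X_g$ before and after each replacement.

Second moments are unaffected by the replacements, and $\sum_g\mathbb EX_g^2\le2v$. Lemma G.1 gives $\mathbb EX_g^4\le C\rho_n^4(\|b_g\|^2+\|B_{g\cdot}\|_F^2)^2$. By Cauchy–Schwarz, the total change vanishes.

For Gaussian errors, $\Sigma^{1/2}B\Sigma^{1/2}$ has trace zero and norm $o(\sqrt v)$. The calculation in (B.6) then shows that the moment generating function of $X/\sqrt v$ converges to that of $\mathcal N(0,1)$. ∎
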